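\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.125in]{geometry}
\usepackage{float}
\floatstyle{ruled}
\newfloat{algorithm}{ht}{loa}
\floatname{algorithm}{Algorithm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tv}{d_{\mathrm{TV}}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Hardness of Optimally Robust Estimation\\ and Subspace Recovery}
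\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that an adversary replaces an $\eps$ fraction of a sample from a product distribution or a Gaussian. With unlimited time the distribution can still be learned to error $O(\eps)$, but all known efficient estimators lose at least a factor $\sqrt{\log(1/\eps)}$. So far the evidence that some loss is necessary has come from lower bounds against restricted classes of algorithms.

Must every efficient estimator give up some robustness? We show that it must, under standard average-case assumptions. A polynomial time estimator that learns binary product distributions to error $O(\eps\log^{a}(1/\eps))$, for any $a<1/2$ and from any polynomial number of samples, would solve Learning Parity with Noise in dimension $d$ in time $2^{d^{1-\Omega(1)}}$. For Gaussian data in $\R^n$ we give a reduction from tensor PCA. Under the usual conjecture for that problem, no polynomial time estimator finds the mean to error $O(\eps)$ from $\poly(n)/\eps^2$ samples, and none recovers a principal subspace at the optimal breakdown point from a comparable number. Thus efficiency, optimal robustness and optimal sample size cannot be had together, which answers a question of Hardt and Moitra for these problems.
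\end{abstract}

\section{Introduction}

An estimator for high-dimensional data should be fast, and it should survive the corruption of part of its input. Hardt and Moitra~\cite{HM} asked whether these demands are compatible. They studied the recovery of a subspace from points with adversarial outliers, and showed under the Small Set Expansion hypothesis that efficient algorithms tolerate fewer outliers than inefficient ones. As their broader goal they asked whether an estimator can be efficient, sample efficient and robust all at once.

The field that grew from such questions has come close to a positive answer. Gaussians and binary product distributions can be learned in polynomial time with an error that depends only on the fraction $\eps$ of corrupted points~\cite{DKKLMS,LRV}. For the mean of a spherical Gaussian, and for product distributions with biases bounded away from $0$ and $1$, the error is $O(\eps\sqrt{\log(1/\eps)})$. The statistically optimal error is $\Theta(\eps)$. Statistical query algorithms cannot close this gap~\cite{DKS17,DKS22}. But lower bounds for a restricted model can mislead, and robust subspace recovery has recently supplied an example~\cite{JV}. This leaves the question:
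\begin{center}
{\slshape ``Is optimal robustness out of reach for every efficient algorithm?''}
\end{center}
We answer it by reductions from two well-studied problems that involve no adversary at all. We use the standard model of corruption.

\begin{definition}
An \emph{$\eps$-corrupted sample} of size $N$ from a distribution $P$ is obtained by drawing $N$ independent points from $P$ and letting an adversary, who sees them, replace at most $\eps N$ of them. An estimator has \emph{error} $\Delta$ for a family of distributions if, for every member of the family and every adversary, its output is within $\Delta$ of the truth with probability at least $2/3$. It is \emph{efficient} if it runs in time $\poly(n,1/\eps)$, where $n$ is the dimension.
\end{definition}

We say that a test \emph{solves} a decision problem if its acceptance probabilities in the two cases differ by at least $1/4$. Logarithms are to base two.

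\subsection{Complexity of Robust Estimation}

In \emph{Learning Parity with Noise} (LPN) with dimension $d$ and bias $\beta$, we may request independent pairs $(u,y)$, where $u$ is uniform in $\F_2^d$ and $y\in\{\pm1\}$. In the \emph{planted} case $\E[y\mid u]=\beta(-1)^{\ip{u,s}}$ for a secret $s$. In the \emph{null} case $y$ is uniform and independent of $u$. The task is to tell which case holds. For constant $\beta<1$ the fastest known algorithm takes time $2^{O(d/\log d)}$~\cite{BKW}.

Our first result concerns product distributions on $\{0,1\}^n$, with error measured in total variation distance. The estimator may output any distribution whose probabilities can be evaluated efficiently. With unlimited time, error $O(\eps)$ is achievable from polynomially many samples~\cite{DKKLMS}.

\begin{theorem}\label{thm:product}
Suppose that binary product distributions have an efficient estimator with error $\Delta(\eps)$.
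\begin{enumerate}
\item If $\Delta=O(\eps\log^a(1/\eps))$ with $0\le a<1/2$, then LPN with any constant bias can be solved in time $2^{O(d^c)}$, for every $c>2/(3-2a)$.
\item If $\Delta=O\big(\eps\sqrt{\log(1/\eps)}/(\log\log(1/\eps))^2\big)$, then LPN with any constant bias can be solved in time $2^{O(d/\log^{3/2}d)}$.
\item If $\Delta=o(\eps\sqrt{\log(1/\eps)})$, then there is one constant $C$ such that, for every $M$ and all small enough $\beta$, LPN with bias $\beta$ and dimension at most $M\log(1/\beta)$ can be solved in time $\beta^{-C}$.
\end{enumerate}
\end{theorem}

In particular, error $O(\eps)$ is impossible in polynomial time if LPN needs time $2^{d^{0.67}}$. In the third part, the exponent of every known algorithm grows with $M$. The theorem puts no limit on the sample size beyond the running time.

The idea of the proof is that an adversary can cheaply erase all low-degree Fourier coefficients of a slightly biased sample. What remains is a mixture of long noisy parities. If the hidden biases are read off a Reed--Solomon codeword, then every one of these parities can be produced from the same LPN oracle.

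\subsection{Sample Efficiency and Subspace Recovery}

For Gaussian data we start from \emph{tensor PCA}~\cite{RM}. The input is a tensor $T\in(\R^n)^{\otimes r}$. In the null case $T=G$ has independent standard Gaussian entries. In the planted case $T=\lambda v^{\otimes r}+G$ for an unknown unit vector $v$. All known polynomial time tests need $\lambda$ of order about $n^{r/4}$. This barrier is supported by sum-of-squares lower bounds~\cite{HKPRSS} and by reductions from hypergraph versions of planted clique~\cite{ZX,BB}. We need it only up to a factor of $n$, and only for a worst-case $v$.

\begin{conjecture}\label{conj}
For every fixed $r\ge5$, no polynomial time test solves tensor PCA of order $r$ with $\lambda=n^{r/4-1}$.
\end{conjecture}

As usual for this problem, algorithms may use real arithmetic and draw Gaussian random variables.

The Tukey median estimates the mean of $\cN(\mu,I_n)$ to Euclidean error $O(\eps)$ from $O(n/\eps^2)$ samples. Filtering uses about as many samples and is efficient, with error $O(\eps\sqrt{\log(1/\eps)})$. See~\cite{DK} for both. We show that no estimator combines their virtues, even if it is granted any polynomial factor in $n$ more samples.

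\begin{theorem}\label{thm:mean}
Assume Conjecture~\ref{conj}. For all constants $M$ and $C$, no efficient estimator for the mean of $\cN(\mu,I_n)$ has error $M\eps$ and uses at most $n^C/\eps^2$ samples.
\end{theorem}

The same reduction applies to subspace recovery with Gaussian noise. Here the clean points are drawn from $\cN(0,I_n+s\,vv^\top)$ with $0<s\le1$, and we want the line spanned by $v$. Depth-based estimators find it from $O(n/s^2)$ samples when the fraction of outliers is a small constant times $s$ (see~\cite{CGR}). Known efficient estimators tolerate a fraction of order $s/\log(1/s)$~\cite{JLT}.

\begin{theorem}\label{thm:pca}
Assume Conjecture~\ref{conj}. For all constants $b>0$ and $C$, no algorithm running in time $\poly(n,1/s)$ can take a $bs$-corrupted sample of size at most $n^C/s^2$ from $\cN(0,I_n+s\,vv^\top)$ and return, with probability $2/3$, a unit vector $\hat v$ with $\ip{\hat v,v}^2\ge b$.
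\end{theorem}

The main tool is an efficient procedure that turns one noisy observation of a vector of Hermite coefficients into many independent samples from a distribution with those coefficients. It loses only a constant factor in signal strength. This matters because a loss of even the square root of the number of coefficients would leave nothing.

The results have two limits. Theorems~\ref{thm:mean} and~\ref{thm:pca} use polynomially small $\eps$ and $s$, and they do not exclude a Gaussian estimator that takes, say, $n/\eps^3$ samples. Theorem~\ref{thm:product} excludes every polynomial sample size, but its hard distributions have biases close to $0$. We do not prove a lower bound against all polynomial sample sizes for Gaussians or for balanced product distributions.

\subsection{Related Work}

The closest earlier results are the statistical query lower bounds of Diakonikolas, Kane and Stewart for Gaussians~\cite{DKS17} and of Diakonikolas, Kane and Sun for product distributions~\cite{DKS22}. Sum-of-squares lower bounds for the Gaussian case appear in~\cite{DKPP}. The idea of spending the corruption on matching low moments comes from~\cite{DKS17}, and we use it throughout. Our contribution is to generate such instances from standard hard problems. To our knowledge no such reduction was known for the tasks above.

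Reductions are known for neighboring tasks. Hopkins and Li~\cite{HL} derive from Small Set Expansion a barrier to \emph{certifying} the conditions that robust mean estimators rely on. Brennan and Bresler~\cite{BB} prove sample complexity lower bounds for robust estimation of \emph{sparse} means from variants of planted clique. Lattice assumptions give hardness for learning Gaussian mixtures~\cite{BRST} and for agnostically learning halfspaces~\cite{DKR}. Those reductions plant a rapidly oscillating signal, whereas ours must imitate a small shift of the whole distribution. It is essential that our adversary can remove points. If it can only insert them, error $O(\eps)$ for a Gaussian mean is achievable efficiently~\cite{DKKLMS18}.

Several ingredients of our proofs are borrowed. Distributions with no low-degree Fourier coefficients are the hard planted constraint satisfaction problems of Feldman, Perkins and Vempala~\cite{FPV}. Turning a dense noisy equation into a sparse one by sampling a preimage under a code is the approach of Bangachev, Bresler, Tiegel and Vaikuntanathan~\cite{BBTV}. Gaussian cloning is from~\cite{BBH}, and partial traces were used for tensor PCA in~\cite{HSSS}. Section~\ref{sec:split} is an algorithmic form of Le Cam's equivalence between a smooth parametric model and a Gaussian shift~\cite{LeCam}.

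\section{A Simple Reduction from Noisy Parities}\label{sec:lpn}

All of our reductions output independent samples from a distribution that is close to a member of the family. The next lemma says that this is enough.

\begin{lemma}\label{lem:couple}
Suppose that $\tv(Q,P)\le\eps/100$. An estimator run on independent samples from $Q$ meets its guarantee for $\eps$-corrupted samples from $P$ with probability at least $0.65$.
\end{lemma}

\begin{proof}
Couple a sample of size $N$ from $P$ with one from $Q$, so that each pair of points differs with probability at most $\eps/100$. Consider the adversary that substitutes the second sample for the first whenever they differ in at most $\eps N$ places. By Markov's inequality this happens with probability at least $0.99$.
\end{proof}

Throughout this section $K$ is a sufficiently large integer and $1\le m\le K$. We set
\[
t=2m+1,\qquad \theta=4^{-K},\qquad \kappa=4m(1+\ln m),\qquad \eps=100(\kappa+2)\theta .
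\]
Note that $K\le\log(1/\eps)\le2K$. The corruption will come from polynomial interpolation.

\begin{lemma}\label{lem:interp}
There are explicit rationals $\lambda_{-m},\dots,\lambda_m$ such that $\sum_i\lambda_i(i/m)^j=\theta^j$ for $0\le j<t$, and $\sum_{i\ne0}|\lambda_i|\le\kappa\theta$.
\end{lemma}

\begin{proof}
Let $z=m\theta\le1/2$, and take the Lagrange coefficients $\lambda_i=\prod_{l\ne i}(z-l)/(i-l)$, where $l$ ranges over $\{-m,\dots,m\}$. They reproduce polynomials of degree at most $2m$, which gives the identities. For $i\ne0$ the numerator has absolute value
\[
\frac{z}{|z-i|}\prod_{l=1}^m(l^2-z^2)\le\frac{2z}{|i|}\,(m!)^2 ,
\]
and the denominator has absolute value $(m+i)!\,(m-i)!\ge(m!)^2$. Hence $|\lambda_i|\le2m\theta/|i|$. Summing over $i\neq0$ gives the bound.
\end{proof}

Define $w_j=\theta^j-\sum_i\lambda_i(i/m)^j$. Then $w_j=0$ for $j<t$, and $|w_j|\le(\kappa+1)\theta$ for all $j$. So for every $k\le K$,
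\begin{equation}\label{eq:l1}
\sum_{S\subseteq[k]}\big|w_{|S|}\big|\le2^K(\kappa+1)\theta\le2^{-K/2}.
\end{equation}

Next we describe the hidden distribution. Let $\F$ be the field with $2^{3K}$ elements and let $\Tr\colon\F\to\F_2$ be its trace. The set of \emph{items} is $\Omega=\F\times\F\times\{\pm1\}$, of size $n=2^{6K+1}$. The polynomials over $\F$ of degree less than $t$ form an $\F_2$-space of dimension $3Kt$. After fixing a basis, we regard an LPN secret of this dimension as such a polynomial $f$, and a vector $u$ as an $\F_2$-linear functional $f\mapsto u(f)$. A shorter secret is padded with zeros, and the vectors $u$ with random bits. Put
\[
\sigma(\alpha,c,b)=b\cdot(-1)^{\Tr(c\,f(\alpha))},\qquad
p_\rho(\omega)=\frac{1+\rho\,\sigma(\omega)}{n}\quad(-1\le\rho\le1).
\]
Exactly half of the items have $\sigma=1$, so each $p_\rho$ is a distribution on $\Omega$, and $p_0$ is uniform.

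\begin{algorithm}
\caption{{\sc Batch}$(k)$. \textbf{Input:} $k\le K$ and an LPN oracle with bias $\beta\ge2^{-K/2}$}
\begin{enumerate}\itemsep0pt\small
\item Draw items $(\alpha_j,c_j,b_j)$, $j\in[k]$, uniformly. If two of the $\alpha_j$ coincide, output the items and stop.
\item Choose each $S\subseteq[k]$ with probability $|w_{|S|}|/\beta$. With the remaining probability, output the items and stop.
\item Request a pair $(u,y)$ from the oracle.
\item Redraw $(c_j)_{j\in S}$ uniformly, subject to $\sum_{j\in S}\Tr(c_j\,q(\alpha_j))=u(q)$ for all $q$ of degree less than $t$.
\item Redraw $(b_j)_{j\in S}$ uniformly, subject to $\prod_{j\in S}b_j=\mathrm{sign}(w_{|S|})\,y$. Output the items.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:batch}
{\sc Batch}$(k)$ runs in time $2^{O(K)}$. In the null case its output has distribution $p_0^{\otimes k}$. In the planted case its output is within total variation distance $(\kappa+1)\theta$ of $p_\theta^{\otimes k}$.
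\end{lemma}

\begin{proof}
Step 2 is well defined by~\eqref{eq:l1}, and it only chooses sets with $|S|\ge t$. Evaluation at $|S|$ distinct points is then injective on polynomials of degree less than $t$. Since the trace form is nondegenerate, the map that sends $(c_j)_{j\in S}$ to the functional $q\mapsto\sum_{j\in S}\Tr(c_jq(\alpha_j))$ is linear and onto. So Step 4 amounts to solving a consistent linear system, and because $u$ is uniform the new $c_j$ are uniform. In the null case the $b_j$ are also uniform and independent of everything else.

Consider the planted case, and fix distinct $\alpha_1,\dots,\alpha_k$. Write $\sigma^S=\prod_{j\in S}\sigma(\omega_j)$. Given $S$, the output has density
\[
1+\mathrm{sign}(w_{|S|})\,\beta\,(-1)^{u(f)}\prod_{j\in S}b_j
=1+\mathrm{sign}(w_{|S|})\,\beta\,\sigma^S
\]
with respect to the uniform distribution. Averaging over Step 2 gives the density $1+\sum_Sw_{|S|}\sigma^S$. Let $A$ be the distribution on all of $\Omega^k$ with this density. The $\alpha_j$ are uniform under $A$, and they fail to be distinct with probability at most $K^22^{-3K}\le\theta$. So the output is within $\theta$ of $A$.

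The density of $p_\rho^{\otimes k}$ is $\sum_S\rho^{|S|}\sigma^S$. By the definition of $w_j$, and since $\sum_i\lambda_i=1$,
\[
A-p_\theta^{\otimes k}
=p_0^{\otimes k}-\sum_i\lambda_i\,p_{i/m}^{\otimes k}
=\sum_{i\ne0}\lambda_i\big(p_0^{\otimes k}-p_{i/m}^{\otimes k}\big).
\]
Lemma~\ref{lem:interp} now gives $\tv(A,p_\theta^{\otimes k})\le\kappa\theta$.
\end{proof}

We turn batches into product distributions by making their size random. Let $\nu=K/16$. Draw $k\sim\Poi(\nu)$, draw $k$ items from $p_\rho$, and record which items occur. The resulting vector in $\{0,1\}^\Omega$ has independent coordinates, with means $1-e^{-\nu p_\rho(\omega)}$. Call this product distribution $\Pi_\rho$. The next claim shows that the distance between $\Pi_\theta$ and $\Pi_0$ grows with $K$, although the cost of the corruption in Lemma~\ref{lem:batch} does not.

\begin{claim}\label{claim:far}
$\tv(\Pi_\theta,\Pi_0)\ge c_0\sqrt K\,\theta$ for an absolute constant $c_0>0$.
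\end{claim}

\begin{proof}
Let $j=\lfloor\nu/2\rfloor$, and consider the event that more than $j$ distinct items with $\sigma=1$ occur. The number of draws with $\sigma=1$ has distribution $\Poi(\nu(1+\rho)/2)$. The probability that some item is drawn twice is at most $\frac{\nu^2}{2}\sum_\omega p_\rho(\omega)^2\le\nu^2/n\le\theta$. Moreover,
\[
\frac{d}{dx}\Pr[\Poi(x)>j]=\Pr[\Poi(x)=j]=\Omega(1/\sqrt\nu)\qquad\text{for }x\in[\nu/2,\nu/2+1],
\]
by Stirling's formula. So the probabilities of the event under $\Pi_\theta$ and $\Pi_0$ differ by at least $\Omega(\sqrt\nu\,\theta)-2\theta$.
\end{proof}

\begin{proposition}\label{prop:lpn}
There is an absolute constant $C_0$ with the following property. Suppose that an efficient estimator for product distributions has error at most
\[
\Delta=\frac{\eps\sqrt{\log(1/\eps)}}{C_0\,m\log(2m)}
\]
at the above values of $n$ and $\eps$. Then LPN with dimension at most $6mK$ and bias at least $2^{-K/2}$ can be solved in time $2^{O(K)}$. The constant in the exponent depends only on the estimator.
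\end{proposition}

\begin{proof}
Since $\eps=O(\theta m\log(2m))$, Claim~\ref{claim:far} gives $\tv(\Pi_\theta,\Pi_0)\ge6\Delta$ when $C_0$ is large enough.

To generate one sample, draw $k\sim\Poi(\nu)$. If $k\le K$, output the indicator vector of the items of {\sc Batch}$(k)$. Otherwise output the zero vector, which happens with probability at most $(e/16)^K\le\theta$. Run the estimator on independent samples of this kind, and let $\widehat\Pi$ be its output. Then estimate
\[
\tv(\widehat\Pi,\Pi_0)=\E_{x\sim\Pi_0}\max\big\{0,\;1-\widehat\Pi(x)/\Pi_0(x)\big\}
\]
to within $\Delta$, with probability $0.99$, from $O(\Delta^{-2})$ draws. Accept if the estimate exceeds $3\Delta$. As $n$, $1/\eps$ and $1/\Delta$ are all $2^{O(K)}$, so is the running time.

\paragraph{Completeness.} In the planted case each sample is within $(\kappa+2)\theta=\eps/100$ of $\Pi_\theta$, by Lemma~\ref{lem:batch}. By Lemma~\ref{lem:couple}, with probability at least $0.65$ the output is within $\Delta$ of $\Pi_\theta$, and hence at least $5\Delta$ from $\Pi_0$. So we accept with probability at least $0.64$.

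\paragraph{Soundness.} In the null case each sample is within $\theta$ of $\Pi_0$. With probability at least $0.65$ the output is within $\Delta$ of $\Pi_0$, so we accept with probability at most $0.36$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
We apply Proposition~\ref{prop:lpn}, recalling that $\log(1/\eps)=\Theta(K)$.

For the first part we may assume $c<1$. Take $K=\lceil d^c\rceil$ and $m=\lceil d/K\rceil$. We need $m\log(2m)=o(K^{1/2-a})$. This holds because $c>2/(3-2a)$ is equivalent to $1-c<c(1/2-a)$.

For the second part, take $K=\lceil d/\log^{3/2}d\rceil$ and $m=\lceil d/K\rceil$. Then $m\log(2m)=o(\log^2K)$, as required.

For the third part, take $m=\lceil M\rceil$ and $K=\lceil2\log(1/\beta)\rceil$. Here $m$ is fixed and $\eps\to0$ as $\beta\to0$, so the error is eventually at most $\Delta$.
\end{proof}

\begin{remark}
Qiao and Valiant~\cite{QV} introduced the problem of learning a distribution on $n$ items from batches of $k$ draws, when an $\eps$ fraction of the batches is corrupted. The optimal error is $\Theta(\eps/\sqrt k)$, and the efficient algorithms of~\cite{CLM,JO} achieve $O(\eps\sqrt{\log(1/\eps)}/\sqrt k)$. Those papers let the adversary insert batches. If it may also remove them, then Theorem~\ref{thm:product} holds for this problem with every error divided by $\sqrt k$. Indeed, run the estimator on outputs of {\sc Batch}$(K)$, and note that $\tv(p_\theta,p_0)=\theta/2$ while $\Delta/\sqrt K<\theta/4$ for large $C_0$.
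\end{remark}

\section{From One Observation to Many Samples}\label{sec:split}

Let $\mu$ be a distribution that we can sample, and let $H$ be a map from its support to $\R^D$ that we can evaluate. For $\theta\in\R^D$, let $Q_\theta$ be the distribution whose density with respect to $\mu$ is proportional to $e^{\ip{\theta,H(x)}}$. If the coordinates of $H$ are orthonormal, then $N$ samples from $Q_\theta$ carry about as much information as one draw from $\cN(\sqrt N\theta,I_D)$. We show how to pass efficiently from the single draw to the samples, without knowing $\theta$. Below, $\|\cdot\|_*$ is the sum of the singular values of a matrix.

\begin{algorithm}
\caption{{\sc Split}. \textbf{Input:} $Y\in\R^D$ and an integer $N$}
\begin{enumerate}\itemsep0pt\small
\item Set $R=\sqrt{2N}\,Y$.
\item For $\tau=2N-1,\,2N-2,\dots,N$:
\item \qquad Draw $x$ with density proportional to $\exp\big(\ip{R,H(x)}/\tau-\|H(x)\|^2/(2\tau)\big)$ with respect to $\mu$.
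\item \qquad Output $x$ and set $R=R-H(x)$.
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{thm:split}
Let $B\ge\sqrt D$ be sufficiently large and let $N\ge B^{12}$. Suppose that
\[
\|H(x)\|\le B\ \text{ for all }x,\qquad \|\E_\mu H\|\le1/N,\qquad\|\E_\mu HH^\top-I\|_*\le1/N .
\]
Let $Y\sim\cN(y,I_D)$ with $\|y\|\le B$, and put $\theta=y/\sqrt{2N}$. Then {\sc Split} can be implemented with $\poly(N)$ operations, so that its output is within total variation distance $O(B^5/\sqrt N)$ of $Q_\theta^{\otimes N}$. Moreover, uniformly in $x$,
\begin{equation}\label{eq:density}
\frac{dQ_\theta}{d\mu}(x)=1+\ip{\theta,H(x)}+O(B^4/N).
\end{equation}
\end{theorem}

\begin{proof}
We have $|\ip{\theta,H}|\le B^2/\sqrt N$. Expanding the exponential gives $\E_\mu e^{\ip{\theta,H}}=1+O(B^4/N)$, and then~\eqref{eq:density}. It follows that
\begin{equation}\label{eq:moments}
\|\E_{Q_\theta}H-\theta\|=O(B^5/N),\qquad
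\|\E_{Q_\theta}HH^\top-I-\theta\theta^\top\|_*=O(B^4/\sqrt N).
\end{equation}
Write $\Gamma_\tau=\cN(\tau\theta,\tau I_D)$. Initially $R\sim\Gamma_{2N}$. We will show that one iteration maps $\Gamma_{\tau+1}$ to a pair $(x,R)$ that is within $O(B^5N^{-3/2})$ of $Q_\theta\otimes\Gamma_\tau$. Summing this error over the $N$ iterations proves the theorem.

Let $(x,R')\sim Q_\theta\otimes\Gamma_\tau$ and put $R^*=R'+H(x)$.

\begin{claim}\label{claim:exact}
On input $R^*$, the output of the iteration has distribution exactly $Q_\theta\otimes\Gamma_\tau$.
\end{claim}

\begin{proof}
Given $R^*$, the density of $x$ with respect to $\mu$ is proportional to
\[
\exp\Big(\ip{\theta,H(x)}-\frac{\|R^*-H(x)-\tau\theta\|^2}{2\tau}\Big)
\;\propto\;\exp\Big(\frac{\ip{R^*,H(x)}}{\tau}-\frac{\|H(x)\|^2}{2\tau}\Big).
\]
The unknown $\theta$ has cancelled. So Step 3 draws $x$ from its conditional distribution, and Step 4 returns the matching $R'$.
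\end{proof}

\begin{claim}\label{claim:close}
The distribution of $R^*$ is within $O(B^5N^{-3/2})$ of $\Gamma_{\tau+1}$.
\end{claim}

\begin{proof}
Let $\gamma$ be the density of $\Gamma_\tau$. The two distributions have densities $\E\,\gamma(\cdot-Z)$, with $Z=H(x)$ in one case and $Z\sim\cN(\theta,I_D)$ in the other. Directional derivatives satisfy $\|\partial_z^k\gamma\|_1\le\sqrt{k!}\,\|z\|^k\tau^{-k/2}$. So by Taylor's theorem,
\[
\big\|\gamma(\cdot-z)-\gamma+\partial_z\gamma-\tfrac12\partial_z^2\gamma\big\|_1\le\|z\|^3\tau^{-3/2}.
\]
Average this expansion over the two choices of $Z$ and subtract. By~\eqref{eq:moments}, the first order terms differ in $L^1$ by $O(B^5/N)\cdot\tau^{-1/2}$. Diagonalizing the difference of the second moments, we see that the second order terms differ by $O(B^4/\sqrt N)\cdot\tau^{-1}$. Finally, $\E\|Z\|^3=O(B^3)$ in both cases. Since $\tau\ge N$, the claim follows.
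\end{proof}

The two claims give the bound for one iteration. It remains to implement Step 3. If $\|R\|\le\tau/B$, then the exponent in that step lies in $[-2,1]$, so rejection sampling from $\mu$ succeeds with probability at least $e^{-3}$ per attempt. We make $N$ attempts, and use an arbitrary point if they all fail or if $\|R\|>\tau/B$. Under $\Gamma_{\tau+1}$ the mean of $R$ has norm at most $2B\sqrt N$, so Gaussian concentration gives $\Pr[\|R\|>\tau/B]\le e^{-\Omega(N/B^2)}$. These failures add only $O(N^{-3/2})$ to the error of an iteration.
\end{proof}

\section{Computational Limits for Gaussian Data}\label{sec:gauss}

Let $\varphi=\cN(0,I_n)$. Let $h_j$ be the Hermite polynomial of degree $j$, normalized in $L^2(\cN(0,1))$, so that $h_1(z)=z$ and $h_2(z)=(z^2-1)/\sqrt2$. For a multi-index $\alpha$ put $h_\alpha(x)=\prod_ih_{\alpha_i}(x_i)$. These polynomials are orthonormal under $\varphi$, and for every unit vector $v$,
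\begin{equation}\label{eq:hermite}
h_j(\ip{v,x})=\sum_{|\alpha|=j}\sqrt{j!/\alpha!}\;v^\alpha\,h_\alpha(x).
\end{equation}
Both of our models are, to first order, Hermite perturbations of $\varphi$. Define
\[
P_{1,\delta}=\cN(\delta v,I_n),\qquad P_{2,\delta}=\cN(0,I_n+\sqrt2\,\delta\,vv^\top).
\]
Expanding their densities in $\delta$, which is a one-dimensional calculation, gives
\begin{equation}\label{eq:score}
\big\|P_{i,\delta}-(1+\delta\,h_i(\ip{v,\cdot}))\,\varphi\big\|_1=O(\delta^2)\qquad(i=1,2).
\end{equation}
The adversary will trade $h_i$ for a combination of Hermite polynomials of high degree. This is impossible in $L^2$ but cheap in $L^1$.

\begin{lemma}\label{lem:approx}
Let $i\in\{1,2\}$, let $t\ge3$ have the parity of $i$, and let $\eta>0$. There are an integer $r\geq t$ of the same parity and a polynomial $g=\sum_{j\in J}g_jh_j$, where $J=\{t,t+2,\dots,r\}$, such that $\E|g(z)-h_i(z)|\le\eta$ for $z\sim\cN(0,1)$.
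\end{lemma}

\begin{proof}
Otherwise $h_i$ is outside the closed span of $h_t,h_{t+2},\dots$ in $L^1$. By the Hahn--Banach theorem there is then a bounded $F$ that is orthogonal to all of these but not to $h_i$. Replace $F$ by its odd or even part, according to the parity of $i$. Now $F$ is orthogonal to every $h_j$ with $j\ge t$, so it agrees almost everywhere with a polynomial. A bounded polynomial is constant, and constants are orthogonal to $h_i$. This is a contradiction.
\end{proof}

The polynomial $g$ does not depend on $n$, and we may take its coefficients $g_j$ to be rational. Let $H=(h_\alpha)_{|\alpha|\in J}$, which has $D\le(n+1)^r$ coordinates. Let $\hat g_v\in\R^D$ be the vector with $\ip{\hat g_v,H(x)}=g(\ip{v,x})$. Its norm is a constant. The next lemma extracts a noisy copy of $\hat g_v$ from a single tensor.

\begin{lemma}\label{lem:tensor}
Let $\Lambda=n^{t/4-2}$ and let $n$ be large. From an instance of tensor PCA of order $r$ with $\lambda=n^{r/4-1}$, we can compute in polynomial time a vector $Y$ and an independent tensor $T'$ as follows. In the planted case $Y\sim\cN(\Lambda\hat g_v,I_D)$ and $T'=(\lambda/\sqrt r)\,v^{\otimes r}+G'$, where $G'$ has independent standard Gaussian entries. In the null case $Y\sim\cN(0,I_D)$ and $T'=G'$.
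\end{lemma}

\begin{proof}
We describe the planted case. The null case is the same with no signal.

Draw $r-1$ fresh standard Gaussian tensors. Apply to the list of $T$ and these tensors an $r\times r$ orthogonal matrix whose first column is $(1,\dots,1)/\sqrt r$. This yields $r$ independent instances with signal $\lambda/\sqrt r$. Keep one as $T'$, and assign one to each $j\in J$.

In the instance assigned to $j$, group the last $r-j$ indices into pairs, take the trace over each pair, and divide by $n^{(r-j)/4}$. Each new entry is a normalized sum of $n^{(r-j)/2}$ old entries, and different new entries use disjoint sets of old ones. Since $\|v\|=1$, we obtain $(n^{j/4-1}/\sqrt r)\,v^{\otimes j}$ plus standard Gaussian noise. As $j\ge t$, this signal exceeds $|g_j|\Lambda$. Multiply by the appropriate $a\in[-1,1]$ and add independent noise of variance $1-a^2$, to obtain $g_j\Lambda\,v^{\otimes j}$ plus standard Gaussian noise.

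Finally, for $|\alpha|=j$, let $Y_\alpha$ be $\sqrt{\alpha!/j!}$ times the sum of the $j!/\alpha!$ entries whose indices have multiplicities $\alpha$. The $Y_\alpha$ are independent Gaussians with variance one and mean $\Lambda g_j\sqrt{j!/\alpha!}\,v^\alpha$. By~\eqref{eq:hermite}, this mean is the corresponding coordinate of $\Lambda\hat g_v$.
\end{proof}

\begin{proposition}\label{prop:gauss}
Fix $i\in\{1,2\}$, $0<\eta\le1$ and $C>0$. There are $r\ge5$, $\delta=n^{-\Theta(1)}$ and $N\ge n^C/(\eta\delta)^2$, and a polynomial time reduction from tensor PCA of order $r$ with $\lambda=n^{r/4-1}$, such that the following holds for large $n$. The reduction outputs $x_1,\dots,x_N\in\R^n$ together with the independent tensor $T'$ of Lemma~\ref{lem:tensor}.
\begin{description}
\item[Completeness:] In the planted case, $(x_1,\dots,x_N)$ is within $o(1)$ of $Q^{\otimes N}$ in total variation, for a distribution $Q$ with $\tv(Q,P_{i,\delta})\le\eta\delta$.
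\item[Soundness:] In the null case, $(x_1,\dots,x_N)$ is within $o(1)$ of $\varphi^{\otimes N}$.
\end{description}
\end{proposition}

\begin{proof}
Choose $t\ge2C+10$ with the parity of $i$, and take $g$ and $r$ from Lemma~\ref{lem:approx}. Let $\mu$ be $\varphi$ conditioned on the box $[-n,n]^n$. Set
\[
B=n^{2r},\qquad N=B^{12},\qquad\delta=\Lambda/\sqrt{2N}.
\]
Since $\Lambda^2\ge n^{C+1}$, we have $N=\Lambda^2/(2\delta^2)\ge n^C/(\eta\delta)^2$ for large $n$.

On the box, $\|H\|\le\sqrt D\cdot O(n^r)\le B$. The complement of the box has probability $e^{-\Omega(n^2)}$. So by Cauchy--Schwarz, the mean and the second moment matrix of $H$ under $\mu$ are within $e^{-\Omega(n^2)}$ of $0$ and $I$. Also $\|\Lambda\hat g_v\|\le B$. Thus Theorem~\ref{thm:split} applies to the vector $Y$ from Lemma~\ref{lem:tensor}. We run {\sc Split} on $Y$, and its output is within $O(1/B)$ of $Q_\theta^{\otimes N}$.

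\paragraph{Completeness.} Here $\theta=\delta\hat g_v$, so $\ip{\theta,H(x)}=\delta\,g(\ip{v,x})$. The error term in~\eqref{eq:density} is $O(B^{-8})=o(\delta)$, and the effect of conditioning on the box is exponentially small. Hence
\[
\big\|Q_\theta-(1+\delta\,g(\ip{v,\cdot}))\,\varphi\big\|_1=o(\delta).
\]
Together with Lemma~\ref{lem:approx} and~\eqref{eq:score}, this gives $\tv(Q_\theta,P_{i,\delta})\le(\eta/2+o(1))\,\delta\le\eta\delta$.

\paragraph{Soundness.} Here $\theta=0$, so $Q_\theta=\mu$, and $\tv(\mu^{\otimes N},\varphi^{\otimes N})\le Ne^{-\Omega(n^2)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
Suppose that such an estimator exists, with $M\ge1$. Apply Proposition~\ref{prop:gauss} with $i=1$ and $\eta=1/(300M)$, and put $\eps=100\eta\delta$. The reduction supplies at least $n^C/\eps^2$ points. Run the estimator on as many of them as it asks for, and accept if its output has norm greater than $\delta/2$. This takes polynomial time, because $1/\eps=\poly(n)$.

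The promised error is $M\eps=\delta/3$. By Lemma~\ref{lem:couple}, with probability at least $0.65-o(1)$ the output is within $\delta/3$ of $\delta v$ in the planted case, and within $\delta/3$ of $0$ in the null case. So the test solves tensor PCA, contradicting Conjecture~\ref{conj}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pca}]
Suppose that such an algorithm exists, with $b\le1$. Apply Proposition~\ref{prop:gauss} with $i=2$ and $\eta=b/100$, and put $s=\sqrt2\,\delta$. Then $N\ge n^C/s^2$ and $\eta\delta\le bs/100$. Run the algorithm for its promised running time. Accept if it returns a unit vector $\hat v$ with $|\ip{T',\hat v^{\otimes r}}|\ge\log n$.

The tensor $T'$ is independent of $\hat v$. In the null case the inner product is therefore a standard Gaussian, and we accept with probability $o(1)$. In the planted case, Lemma~\ref{lem:couple} gives $\ip{\hat v,v}^2\ge b$ with probability at least $0.65-o(1)$. The inner product is then a standard Gaussian plus a term of absolute value at least $b^{r/2}n^{r/4-1}/\sqrt r$, which grows polynomially in $n$. So we accept with probability at least $0.65-o(1)$, again contradicting Conjecture~\ref{conj}.
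\end{proof}

\end{document}
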